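\documentclass[12pt]{amsart}
\usepackage{mathptmx}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\tr}{tr}
\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\L{{\mathbb L}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\Gm{{\mathbb G_m}}
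\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cM{{\mathcal M}}
\def\fu{{\mathfrak u}}
\def\ud{{\underline{d}}}
\def\ue{{\underline{e}}}
\def\uf{{\underline{f}}}
\def\ug{{\underline{g}}}
\def\udim{{\underline{\dim}\,}}
\def\KV{{K_0(\mathrm{Var})}}
\def\st{{\mathrm{st}}}

\begin{document}

\title[Quantum cohomology of quiver Grassmannians]{Quantum cohomology of quiver Grassmannians\\ and of varieties with a cell decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every smooth projective complex variety that decomposes into affine spaces has generically semisimple big quantum cohomology. In particular, this holds for all rational homogeneous spaces $G/P$.

For quiver Grassmannians of rigid modules, such a decomposition is conjectured. We prove the identity that it predicts in the Grothendieck ring of varieties, for every quiver, and deduce semisimplicity unconditionally. Semisimplicity also follows for flag varieties of rigid modules and for all fine moduli spaces of representations of acyclic quivers.
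\end{abstract}

\maketitle

\section*{Introduction}

\noindent
The coefficients of an acyclic cluster variable are Euler characteristics of quiver Grassmannians $\Gr_\ue(M)$ of an exceptional module $M$ (\cite{CC06}, \cite{CK06}). Lorscheid approaches these numbers in \cite{Lor15} through decompositions of $\Gr_\ue(M)$ into affine spaces, which yield the cohomology groups as well. This leaves two questions: what else does such a decomposition say about a variety, and how much of it is true for every exceptional module? This text gives an answer to both in terms of quantum cohomology.

\subsection*{Cell decompositions of quiver Grassmannians}
Cerulli Irelli, Esposito, Franzen and Reineke conjecture in \cite{CEFR21} that $\Gr_\ue(M)$ has a cell decomposition whenever $M$ is rigid. They prove this for quivers of Dynkin and extended Dynkin type, extending work of Lorscheid and Weist on type $\widetilde D$ (\cite{LW19}). Rupel and Weist treat generalized Kronecker quivers in \cite{RW20}. For an arbitrary quiver, it is known that $\Gr_\ue(M)$ is rational (\cite{Fra19}), and that it has a polynomial point count and \emph{property (S)}, which means essentially that its Chow ring is its integral cohomology ring (\cite{CEFR21}).

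\subsection*{Semisimple quantum cohomology}
The big quantum cohomology of a smooth projective variety is a deformation of its cohomology ring. If it is generically semisimple, then the Gromov--Witten invariants of genus $0$ determine those of every genus (\cite{Tel12}). Dubrovin's conjecture (\cite{Dub98}) relates semisimplicity to the existence of a full exceptional collection.

Semisimplicity has been established family by family. It holds for toric varieties (\cite{Iri07}) and is preserved by blowing up points (\cite{Bay04}). It is expected for all rational homogeneous spaces, and has been shown for (co)minuscule ones (\cite{CMP10}), for the isotropic Grassmannian $\mathrm{IG}(2,6)$ (\cite{GMS15}) and for coadjoint varieties (\cite{PS21}), among others. The difficulty is that the small quantum cohomology of $G/P$ is often not semisimple (\cite{CP11}), while the big one is hard to compute.

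\subsection*{Additive invariants from blow-ups}
Iritani (\cite{Iri23}) and Iritani and Koto (\cite{IK23}) decompose the quantum cohomology of blow-ups and of projective bundles. These two theorems are the deep input of this text. The idea of extracting additive invariants from them is due to Katzarkov, Kontsevich, Pantev and Yu (\cite{KKPY25}), whose theory of atoms is aimed at rationality questions. The invariant that we use is a numerical shadow of theirs, and we give a direct proof of its additivity.

Rationality alone does not help with semisimplicity, since nothing is known about the centres in a factorization of a birational map. We use instead Bittner's presentation (\cite{Bit04}) of the Grothendieck ring $\KV$, as Bondal, Larsen and Lunts do for derived categories in \cite{BLL04}. For a variety with a cell decomposition, the unknown centres then cancel. We have not found the resulting statements on semisimplicity in the literature.

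\subsection*{The main results of this text}
Let $\L\in\KV$ be the class of the affine line. The following is part of Theorem \ref{thm: main}.

\begin{thmA}
Let $X$ be a smooth projective complex variety that is a disjoint union of finitely many locally closed affine spaces. Then the big quantum cohomology of $X$ is generically semisimple.
\end{thmA}

This covers every $G/P$ and every smooth projective variety with a torus action that has finitely many fixed points (Corollary \ref{cor: torus}). The hypothesis enters only through the class of $X$ in $\KV$. We determine this class for the varieties that concern us (Theorems \ref{thm: rigid} and \ref{thm: moduli}), which leads to our second result (Theorem \ref{thm: quivers}).

\begin{thmB}
Let $M$ be a rigid representation of any quiver and $\ue$ a dimension vector. Then
\[
 \bigl[\Gr_\ue(M)\bigr] \quad = \quad \sum_{i\geq0}\ b_{2i}\bigl(\Gr_\ue(M)\bigr)\ \L^i \qquad\text{in }\KV,
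\]
where $b_{2i}$ is the Betti number, and the big quantum cohomology of $\Gr_\ue(M)$ is generically semisimple. The latter holds also for all varieties of flags of subrepresentations of $M$ and for all fine moduli spaces $\cM^\Theta_\ud$ of an acyclic quiver.
\end{thmB}

We do not settle the conjecture of \cite{CEFR21} itself: an identity in $\KV$ does not provide cells. On the other hand, semisimplicity is not a consequence of property (S), see Example \ref{ex: barlow}.

\subsection*{Content overview}
Section \ref{section: setup} fixes the notation and introduces the \emph{defect} of a variety, which measures the failure of semisimplicity. In Section \ref{section: defect}, we extend the defect to $\KV$. In Section \ref{section: rigid}, we compute the classes of quiver Grassmannians of rigid modules. In Section \ref{section: moduli}, we treat moduli spaces of representations with an ordered basis. Section \ref{section: main} contains the proofs of the main results, followed by consequences and examples.

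\section{Setup}
\label{section: setup}

\noindent
All varieties are reduced and defined over $\C$. They may be empty or disconnected.

\subsection{Quiver Grassmannians and moduli spaces}
Let $Q$ be a finite quiver with Euler form $\langle-,-\rangle$. A representation $M$ is \emph{rigid} if $\Ext^1(M,M)=0$, and \emph{exceptional} if it is moreover indecomposable. The support of a rigid representation has no oriented cycles, so we assume throughout that $Q$ is acyclic.

The \emph{quiver Grassmannian} $\Gr_\ue(M)$ is the projective variety of subrepresentations of $M$ with dimension vector $\ue$. For a sequence $\ue^\bullet=(\ue^1\leq\dotsb\leq\ue^k)$, we write $\Fl_{\ue^\bullet}(M)$ for the variety of chains of subrepresentations with these dimension vectors. It is a fibre of a $\GL_\ud$-equivariant morphism from a smooth variety to the representation space $\Rep_\ud$, where $\ud=\udim M$. If $M$ is rigid, then its orbit is open, and therefore $\Fl_{\ue^\bullet}(M)$ is smooth.

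Let $\Theta\in\Z^{Q_0}$ define a slope stability such that every semistable representation of dimension $\ud$ is stable, and assume that $\ud$ is indivisible. Then the moduli space $\cM^\Theta_\ud$ of stable representations is smooth and projective and carries a universal family (\cite{Kin94}). We call it a \emph{fine moduli space}.

\subsection{The Grothendieck ring}
The ring $\KV$ is generated by the isomorphism classes of varieties, subject to $[X]=[Z]+[X-Z]$ for closed $Z\subset X$. A Zariski locally trivial fibration has the class of the product of base and fibre. The source and the target of a bijective morphism have the same class, since the characteristic is $0$.

We call $x\in\KV$ \emph{constant} if a positive multiple of $x$ is congruent to an integer modulo $\L-1$. The constant classes form a subring that contains $\Z[\L]$.

\begin{lemma}\label{lemma: constant}
Let $X$ be a projective variety.
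\begin{enumerate}
 \item If $X'\to X$ is a tower of projectivized vector bundles of constant positive ranks and $[X']$ is constant, then $[X]$ is constant.
 \item If $\Gm$ acts on $X$ through a linear action on an ambient projective space, then $[X]\equiv[X^\Gm]$ modulo $\L-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $[\P^{r-1}]\equiv r$. For (2), diagonalize the action and stratify the projective space by the orbits $O$ of the diagonal torus. Either $\Gm$ fixes $O$ pointwise, or it acts on $O$ by translations through a one-dimensional subtorus $T$. In the latter case $O\simeq T\times O/T$, so that $X\cap O$ is a product of $T$ with a variety, and its class is divisible by $\L-1$.
\end{proof}

\subsection{Quantum cohomology}
Let $Y$ be a connected smooth projective variety. We write $H(Y)$ for its even cohomology with complex coefficients, and $\Eff(Y)$ for the monoid of effective curve classes in $H_2(Y,\Z)$ modulo torsion. Decompose $\tau\in H(Y)$ as $\tau_0+\tau_2+\tau'$, where $\tau_i$ has degree $i$ and $\tau'$ collects the degrees $\geq4$. After applying the string and divisor equations, the \emph{big quantum product} is given by
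\[
 (a\star_\tau b,\,c) \quad = \quad \sum_{d\in\Eff(Y)} z^d\,e^{\tau_2\cdot d}\ \sum_{n\geq0}\ \frac1{n!}\,\langle a,b,c,\tau',\dotsc,\tau'\rangle_{0,n+3,d}\,,
\]
where $z^d$ is the Novikov variable and $(-,-)$ is the Poincar\'e pairing.

We give $z^d$ the degree $2c_1(Y)\cdot d$, and a coordinate dual to a class of degree $k$ the degree $2-k$. Let $\Lambda_Y$ be the graded ring that is spanned by the homogeneous series
\begin{equation}\label{eq: series}
 F \quad = \quad \sum_{d\in\Eff(Y)} z^d\,e^{\tau_2\cdot d}\,P_d(\tau')
\end{equation}
with polynomials $P_d$. It is a subring of the usual coefficient ring $\C[\![z,\tau]\!]$, and it is a domain. By the dimension axiom, the structure constants of $\star_\tau$ in a homogeneous basis are homogeneous elements of $\Lambda_Y$. Thus $H(Y)\otimes\Lambda_Y$ is a commutative $\Lambda_Y$-algebra.

\begin{df}
Let $\sigma(Y)$ be the rank of the trace form $(a,b)\mapsto\tr(a\star_\tau b\star_\tau-)$ on $H(Y)\otimes\Lambda_Y$. The \emph{defect} of $Y$ is
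\[
 \delta(Y) \quad = \quad \dim H^\ast(Y,\C)\ -\ \sigma(Y).
\]
The defect of a disconnected smooth projective variety is the sum of the defects of its components.
\end{df}

Over an algebraic closure of the fraction field of $\Lambda_Y$, the number $\sigma(Y)$ counts the maximal ideals of the quantum cohomology ring. Hence $\delta(Y)\geq0$, with equality if and only if $Y$ has no odd cohomology and this ring is a product of fields. In this case, we say that $Y$ has \emph{generically semisimple big quantum cohomology}. A point has defect $0$.

\section{The defect as an additive invariant}
\label{section: defect}

\subsection{The decomposition theorems}
Let $Y$ be connected, smooth and projective, and let $r\geq2$. We consider two kinds of morphisms $\pi:\widetilde Y\to Y$ at once.
\begin{enumerate}
 \item[(a)] $\pi$ is the blow-up of a connected smooth subvariety $Z$ of codimension $r$. We put $(Y_1,\dotsc,Y_r)=(Y,Z,\dotsc,Z)$.
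 \item[(b)] $\pi$ is the projectivization of a vector bundle of rank $r$. We put $(Y_1,\dotsc,Y_r)=(Y,\dotsc,Y)$.
\end{enumerate}
In both cases, $\iota_j:Y_j\to Y$ denotes the inclusion. Let $z$ be the Novikov variables of $Y$, let $t$ be the coordinates on $H(\widetilde Y)$, and let $q$ be the Novikov variable of a line in a fibre of $\pi$. It has degree $2(r-1)$ in case (a) and $2r$ in case (b). For a suitable positive integer $N$, we work over the domain
\[
 S \quad = \quad \C[q^{\pm1/N}][\![z,t]\!].
\]
The Novikov variables of $\widetilde Y$ and $Y_j$ are sent to $S$ by degree preserving rules
\[
 z^d\longmapsto z^{\pi_\ast d}\,q^{\,l(d)} \qquad\text{and}\qquad z^d\longmapsto z^{\iota_{j\ast}d}\,q^{\,l_j(d)},
\]
respectively. Here $l$ and $l_j$ are linear forms, and the map $d\mapsto(\pi_\ast d,l(d))$ is injective. In case (a), for instance, $-l$ is the intersection with the exceptional divisor.

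\begin{thm}[Iritani; Iritani and Koto]\label{thm: iritani}
There are elements $\varsigma_j\in H(Y_j)\otimes S$, homogeneous of degree $2$, with the following properties.
\begin{enumerate}
 \item The Jacobian matrix of $t\mapsto(\varsigma_1,\dotsc,\varsigma_r)$ at $z=t=0$ is invertible over $\C[q^{\pm1/N}]$.
 \item There is an isomorphism of $S$-algebras
 \[
  \bigl(H(\widetilde Y)\otimes S,\ \star_t\bigr) \quad \simeq \quad \prod_{j=1}^r\ \bigl(H(Y_j)\otimes S,\ \star_{\varsigma_j}\bigr).
 \]
\end{enumerate}
\end{thm}

Case (a) is \cite[Theorem 1.1, Corollary 1.2 and Theorem 5.18]{Iri23}. Case (b) is the decomposition theorem of \cite[Section 5]{IK23}, whose hypothesis on global generation is met after twisting the bundle with a line bundle. These theorems are stated for the full cohomology and preserve the parity, and we have set the odd variables to $0$. They are stated over Laurent series in $q^{-1/N}$, but by homogeneity every monomial in $z$ and $t$ comes with a single power of $q$.

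Note that the constant term of the $H^2$-component of $\varsigma_j$ is a complex cohomology class, again by homogeneity. Thus $\tau=\varsigma_j$ can be substituted into a series \eqref{eq: series}.

\subsection{The substitutions are generic}
A specialization can lower the rank of the trace form, and the map $\iota_{j\ast}$ on curve classes need not be injective. The next lemma shows that nevertheless no information is lost.

\begin{lemma}\label{lemma: injective}
The ring homomorphisms $\Lambda_{\widetilde Y}\to S$ and $\Lambda_{Y_j}\to S$ that are given by $\tau=t$ and $\tau=\varsigma_j$, respectively, are injective.
\end{lemma}

\begin{proof}
Let $F$ be a non-zero series as in \eqref{eq: series}. For $\widetilde Y$, its image is $\sum z^{\pi_\ast d}q^{l(d)}e^{t_2\cdot d}P_d(t')$. Different classes $d$ give different monomials in $z$ and $q$, so the image is not zero.

For $Y_j$, it suffices to show that the image is not zero after setting $q^{1/N}=1$. Fix an ample class $\omega$ on $Y$. Among the classes $d$ with $P_d\neq0$, choose $d_0$ such that $\omega\cdot\iota_{j\ast}d_0$ is minimal, and put $D=\iota_{j\ast}d_0$. Since $\iota_j^\ast\omega$ is ample, the sum
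\[
 f(\tau) \quad = \quad \sum_{d\in\Eff(Y_j),\ \iota_{j\ast}d=D} e^{\tau_2\cdot d}\,P_d(\tau')
\]
is finite. Different classes $d$ define different linear forms on $H^2(Y_j,\C)$, and the corresponding exponentials are linearly independent over the polynomials in $\tau'$. Therefore $f$ is a non-zero entire function on $H(Y_j)$.

Let $\bar\varsigma(t)$ be the restriction of $\varsigma_j$ to $z=0$ and $q^{1/N}=1$. By the minimality of $d_0$, the coefficient of $z^D$ in the image of $F$ is $f(\bar\varsigma(t))$. The Taylor series of $f$ at $\bar\varsigma(0)$ is not zero, and $\bar\varsigma$ is a formal submersion by Theorem \ref{thm: iritani} (1). Hence $f(\bar\varsigma(t))\neq0$.
\end{proof}

\begin{prop}\label{prop: additive}
In both cases (a) and (b), we have $\delta(\widetilde Y)=\delta(Y_1)+\dotsb+\delta(Y_r)$.
\end{prop}

\begin{proof}
The rank of a matrix over a domain does not change under an injective homomorphism to another domain. By Lemma \ref{lemma: injective}, the trace form of the left hand side of Theorem \ref{thm: iritani} (2) has rank $\sigma(\widetilde Y)$, and that of the $j$-th factor on the right hand side has rank $\sigma(Y_j)$. The trace form of a product is the orthogonal sum of the trace forms of the factors. Thus $\sigma(\widetilde Y)=\sum\sigma(Y_j)$. The same formula holds for the total dimension of the cohomology.
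\end{proof}

\subsection{Extension to the Grothendieck ring}
By \cite[Theorem 3.1 and Remark 3.2]{Bit04}, the group $\KV$ is generated by the classes of connected smooth projective varieties, and a complete set of relations is
\[
 [\widetilde Y]-[E] \quad = \quad [Y]-[Z],
\]
where $\widetilde Y$ is the blow-up of $Y$ along a connected smooth subvariety $Z\subsetneq Y$ and $E$ is the exceptional divisor.

\begin{thm}\label{thm: measure}
There is a unique group homomorphism $\delta:\KV\to\Z$ that sends the class of every smooth projective variety to its defect. It vanishes on $(\L-1)\cdot\KV$ and on all constant classes.
\end{thm}

\begin{proof}
Let $Z\subset Y$ have codimension $r$. For $r=1$, Bittner's relation is trivial. For $r\geq2$, the divisor $E$ is the projectivized normal bundle of $Z$, and Proposition \ref{prop: additive} gives
\[
 \delta(\widetilde Y)-\delta(E) \quad = \quad \delta(Y)+(r-1)\,\delta(Z)-r\,\delta(Z) \quad = \quad \delta(Y)-\delta(Z).
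\]
This proves the first claim. For smooth projective $Y$, we have $(\L-1)[Y]=[Y\times\P^1]-2[Y]$, on which $\delta$ vanishes by case (b). These elements span $(\L-1)\cdot\KV$. Since $\delta(1)=0$ and $\Z$ has no torsion, $\delta$ vanishes on every constant class.
\end{proof}

\section{Quiver Grassmannians of rigid modules}
\label{section: rigid}

\noindent
We call a representation $M$ \emph{polynomial} if $[\Gr_\ue(M)]\in\Z[\L]$ for all $\ue$. In this section, we transport this property along the exchange graph of the cluster category. The argument follows the proof of the Caldero--Chapoton formula in \cite{CK06}, with the geometry of \cite{CEFR21} in place of Euler characteristics.

\subsection{Extensions}
Let $0\to M'\to M\to M''\to0$ be an exact sequence whose class spans $\Ext^1(M'',M')$. If $\Ext^1(M'',M')\neq0$, then the Auslander--Reiten formulas provide non-zero morphisms $\varphi:M'\to\tau M''$ and $\psi:\tau^{-1}M'\to M''$, which are unique up to scalars. We put $D=\ker\varphi$ and $A=\coker\psi$. Define
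\[
 W_{\uf,\ug} \quad = \quad \bigl\{\,(N',N'')\in\Gr_\uf(M')\times\Gr_\ug(M'')\ \bigl|\ \Ext^1(N'',M'/N')=0\,\bigr\}.
\]
We use the following facts from \cite[Section 3]{CEFR21}. If $\Ext^1(M'',M')=0$, then $W_{\uf,\ug}$ is the whole product. Otherwise, it is the complement of the closed subset given by $N'\subset D$ and $N''\supset\im\psi$, so that
\begin{equation}\label{eq: W}
 [W_{\uf,\ug}] \ = \ [\Gr_\uf(M')]\,[\Gr_\ug(M'')] \ - \ [\Gr_\uf(D)]\,[\Gr_{\ug-\udim\im\psi}(A)].
\end{equation}
The subrepresentations of $M$ whose intersection with $M'$ has dimension $\uf$ and whose image in $M''$ has dimension $\ug$ form a Zariski locally trivial bundle over $W_{\uf,\ug}$. Its fibres are affine spaces of dimension $\langle\ug,\udim M'-\uf\rangle$. Hence
\begin{equation}\label{eq: extension}
 [\Gr_\ue(M)] \quad = \quad \sum_{\uf+\ug=\ue,\ W_{\uf,\ug}\neq\emptyset} \L^{\langle\ug,\,\udim M'-\uf\rangle}\ [W_{\uf,\ug}],
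\end{equation}
and all exponents in this sum are non-negative.

\begin{lemma}\label{lemma: extension}
In this situation, the following holds.
\begin{enumerate}
 \item If $\Ext^1(M'',M')=0$ and $M'$ and $M''$ are polynomial, then so is $M$.
 \item If $\Ext^1(M'',M')\neq0$ and $M$, $D$ and $A$ are polynomial, then $M'$ is polynomial if and only if $M''$ is polynomial.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear from \eqref{eq: extension}. For (2), assume first that $M'$ is polynomial and take $\ue=\udim M'+\ug$. Since $D\neq M'$, the term with $\uf=\udim M'$ in \eqref{eq: extension} is $[\Gr_\ug(M'')]$, without a power of $\L$. By \eqref{eq: W}, all other terms lie in the $\Z[\L]$-span of $1$ and of the classes $[\Gr_{\ug'}(M'')]$ with $\ug'>\ug$. Descending induction on $\ug$ shows that $M''$ is polynomial.

Assume now that $M''$ is polynomial. Since $\im\psi\neq0$, the term with $\ug=0$ in \eqref{eq: extension} is $[\Gr_\ue(M')]$. The other terms involve $M'$ only through $[\Gr_\uf(M')]$ with $\uf<\ue$, and we conclude by induction on $\ue$.
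\end{proof}

\subsection{Mutations}
Let $\cC=D^b(Q)/\tau^{-1}[1]$ be the cluster category of $Q$. The projection $D^b(Q)\to\cC$ is a triangle functor (\cite{Kel05}). We recall the following from \cite{BMRRT06}. The indecomposable objects of $\cC$ are the indecomposable representations and the shifts $P_p[1]$ of the indecomposable projectives. Every exceptional representation is a summand of a cluster tilting object, and every basic cluster tilting object is reached from $\bigoplus P_p[1]$ by mutations. If a mutation replaces $T\oplus U$ by $T\oplus U^\ast$, then $\Ext^1_\cC(U,U^\ast)$ and $\Ext^1_\cC(U^\ast,U)$ have dimension $1$, and the middle terms of both non-split triangles lie in $\add T$.

\begin{thm}\label{thm: rigid}
Every rigid representation is polynomial.
\end{thm}

\begin{proof}
By Lemma \ref{lemma: extension} (1), a rigid representation is polynomial if its indecomposable summands are. It suffices therefore to show that mutations preserve the following property of a cluster tilting object, which holds trivially for $\bigoplus P_p[1]$: all summands that are representations are polynomial. Assume that $T\oplus U$ has this property. Then every representation in $\add T$ is polynomial. We may assume that $U^\ast$ is a representation, and we have to show that it is polynomial.

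Suppose that $U=P_p[1]$. Then $\dim U^\ast_p=1$, and the two triangles come from the non-zero morphisms $P_p\to U^\ast$ and $U^\ast\to I_p$, where $I_p$ is the injective at $p$. The cokernel $A$ of the first and the kernel $D$ of the second are summands of the middle terms, so they are polynomial. A subrepresentation $N$ of $U^\ast$ has $N_p=0$ if and only if $N\subset D$, and it has $N_p\neq0$ if and only if it contains the image of $P_p$. Thus every quiver Grassmannian of $U^\ast$ is one of $D$ or of $A$.

Suppose that $U$ is a representation. Since $\Ext^1_\cC(U,U^\ast)$ is the direct sum of $\Ext^1(U,U^\ast)$ and the dual of $\Ext^1(U^\ast,U)$, we can write $\{U,U^\ast\}=\{M',M''\}$ with $\dim\Ext^1(M'',M')=1$. One triangle comes from the non-split sequence $0\to M'\to M\to M''\to0$, so $M\in\add T$. The other one comes from $\varphi:M'\to\tau M''\simeq M''[1]$, and its middle term is
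\[
 \ker\varphi\ \oplus\ (\coker\varphi)[-1].
\]
In $\cC$, the shift $[-1]$ is $\tau^{-1}$. On representations, $\tau^{-1}$ is right exact and sends $\varphi$ to a non-zero multiple of $\psi$. Hence $D=\ker\varphi$ and $A=\coker\psi$ are summands of this middle term and lie in $\add T$. By Lemma \ref{lemma: extension} (2), $U^\ast$ is polynomial.
\end{proof}

\section{Moduli of representations with an ordered basis}
\label{section: moduli}

\noindent
The Harder--Narasimhan recursion (\cite{Rei03}) computes the classes of quiver moduli after inverting the elements $\L^n-1$. This is of no use modulo $\L-1$. We therefore add complete flags to the data, which turns every wall crossing into a simple flip. This device is familiar from parabolic bundles (\cite{BH95}, \cite{Tha96}). It applies equally to flag varieties of exceptional modules.

\subsection{Patterns and weights}
Let $\cB=\coprod_{p\in Q_0}\cB_p$ be a non-empty finite set with a linear order on each $\cB_p$. For $\beta\subset\cB$, let $\langle\beta\rangle$ be the $Q_0$-graded vector space with basis $\beta$. Let $G=\prod\GL(\langle\cB_p\rangle)$, and let $B\subset G$ be the stabilizer of the spaces $F_b=\langle c\,|\,c\leq b\rangle$ for $b\in\cB$. Every graded subspace $N\subset\langle\cB\rangle$ lies in the $B$-orbit of a unique $\langle\beta\rangle$, which is its Schubert cell. We write $\beta=\beta(N)$. It is characterized by $\dim(N\cap F_b)=\#\{c\in\beta\,|\,c\leq b\}$.

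A \emph{pattern} is a set $\cE$ of triples $(\alpha,b,c)$ with $\alpha:p\to p'$ in $Q_1$, $b\in\cB_p$ and $c\in\cB_{p'}$ such that $(\alpha,b,c)\in\cE$ implies $(\alpha,b',c')\in\cE$ for all $b'\geq b$ and $c'\leq c$. Let $V_\cE$ be the vector space of all representations on $\langle\cB\rangle$ for which the coefficient of $c$ in $M_\alpha(b)$ vanishes unless $(\alpha,b,c)\in\cE$. In other words, the arrows of the coefficient quiver lie in $\cE$. The space $V_\cE$ is stable under $B$.

A \emph{weight} is a function $\theta:\cB\to\Q$ that is strictly decreasing on each $\cB_p$. We put $\theta(\beta)=\sum_{b\in\beta}\theta(b)$ and $\mu(\beta)=\theta(\beta)/\#\beta$. A representation $M\in V_\cE$ is \emph{$\theta$-stable} if $\mu(\beta(N))<\mu(\cB)$ for all subrepresentations $0\neq N\neq M$, and \emph{$\theta$-semistable} if the weak inequalities hold. The weight is \emph{generic} if $\mu(\beta)\neq\mu(\cB)$ for all $\emptyset\neq\beta\neq\cB$. Patterns and weights restrict to subsets of $\cB$.

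\begin{lemma}\label{lemma: weights}
Let $\beta,\gamma\subset\cB$.
\begin{enumerate}
 \item Let $u:\langle\gamma\rangle\to\langle\beta\rangle$ be a graded linear map with $u(b)\in F_b$ for all $b\in\gamma$. Then $\theta(\beta(\im u))\geq\theta(\gamma-\beta(\ker u))$.
 \item Let $\cB=\beta\amalg\gamma$ and let $N\subset\langle\cB\rangle$ be a graded subspace. Put $N'=N\cap\langle\beta\rangle$, and let $N''$ be the projection of $N$ to $\langle\gamma\rangle$. Then $\theta(\beta(N')\cup\beta(N''))\geq\theta(\beta(N))$.
\end{enumerate}
In both parts, equality holds only if the two subsets of $\cB$ coincide.
\end{lemma}

\begin{proof}
In both parts, the two subsets have the same number of elements in each $\cB_p$. For every $b$, the left one has at least as many elements $\leq b$ as the right one. In (1), this follows from $u(\langle\gamma\rangle\cap F_b)\subset\im u\cap F_b$. In (2), it follows from $\dim(N\cap F_b)\leq\dim(N'\cap F_b)+\dim(N''\cap F_b)$. Since $\theta$ is strictly decreasing, the claims follow.
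\end{proof}

If $g\in B$ fixes a stable $M$ and $c$ is an eigenvalue of $g$, then $u=g-c$ is an endomorphism of $M$ with a non-zero kernel. If $u\neq0$, then part (1) gives $\mu(\beta(\im u))\geq\mu(\cB-\beta(\ker u))>\mu(\cB)$, which is impossible. So $B/\Gm$ acts freely on the stable locus $V_\cE^\st$.

The smooth variety $G\times_BV_\cE$ is projective over the space of all representations on $\langle\cB\rangle$, on which $G$ has only constant invariants since $Q$ is acyclic. A multiple of $\theta-\mu(\cB)$ defines a relatively ample $G$-linearized line bundle. One-parameter subgroups that have a limit correspond to filtrations by subrepresentations, and the Hilbert--Mumford criterion yields the above notions of stability, as in \cite{Kin94}. For generic $\theta$, we obtain a smooth projective variety
\[
 X(\cE,\theta) \quad = \quad V_\cE^\st/B \quad = \quad (G\times_BV_\cE)^\st/G,
\]
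over which $V_\cE^\st$ is a principal $B/\Gm$-bundle.

\subsection{Wall crossing}

\begin{thm}\label{thm: moduli}
For every pattern $\cE$ and every generic weight $\theta$, the class of $X(\cE,\theta)$ lies in $\Z[\L]$.
\end{thm}

\begin{proof}
We use induction on $\#\cB$. For $\#\cB=1$, the variety is a point. Let $\#\cB\geq2$. Choose a sink $p$ of the full subquiver on the vertices with $\cB_p\neq\emptyset$, and let $b$ be the smallest element of $\cB_p$. Then $\langle b\rangle$ is a subrepresentation of every $M$. Raising $\theta(b)$ far enough leads to a weight without stable representations.

The weights form a convex cone. The hyperplanes $\mu(\beta)=\mu(\cB)$ cut it into chambers, on which $X(\cE,\theta)$ does not change. Such a hyperplane determines the unordered pair $\{\beta,\cB-\beta\}$. It suffices therefore to compare two generic weights $\theta_\pm$ close to a weight $\theta_0$ that lies on precisely one hyperplane, given by $\cB=\beta\amalg\gamma$. We add a constant so that $\theta_0(\beta)=\theta_0(\gamma)=0$, and we choose the signs so that $\beta$ has smaller $\theta_+$-slope than $\gamma$. The restrictions of $\theta_0$ to $\beta$ and $\gamma$ are generic. Let $X_\beta$ and $X_\gamma$ be the corresponding moduli spaces, let $X_\pm=X(\cE,\theta_\pm)$, and let $X^\circ$ be the open subset of $\theta_0$-stable points, which is common to $X_+$ and $X_-$.

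A representation is $\theta_+$-stable if and only if it is $\theta_0$-semistable and has no subrepresentation $N$ with $\beta(N)=\gamma$. If it is not $\theta_0$-stable, then it has a subrepresentation with $\beta(N)=\beta$. After applying an element of $B$, this is $\langle\beta\rangle$, and
\begin{equation}\label{eq: block}
 M \quad = \quad \begin{pmatrix} M'&\xi\\ 0&M''\end{pmatrix}
\end{equation}
with respect to $\langle\beta\rangle\oplus\langle\gamma\rangle$. Subrepresentations of $M'$ and preimages of subrepresentations of $M''$ show that both blocks are $\theta_0$-semistable, and hence stable.

Conversely, consider any $M\in V_\cE$ of the form \eqref{eq: block} with stable blocks. Let $V_{\gamma\beta}\subset V_\cE$ be the space of the possible $\xi$, and let $\fu$ be the space of graded linear maps $u:\langle\gamma\rangle\to\langle\beta\rangle$ with $u(b)\in F_b$ for all $b\in\gamma$. The map
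\[
 \partial:\ \fu\ \longrightarrow\ V_{\gamma\beta}, \qquad u\ \longmapsto\ uM''-M'u,
\]
is injective. Indeed, a non-zero $u$ in its kernel is a morphism $M''\to M'$, and Lemma \ref{lemma: weights} (1) would give
\[
 0\ \geq\ \theta_0\bigl(\beta(\im u)\bigr)\ >\ \theta_0\bigl(\gamma-\beta(\ker u)\bigr)\ \geq\ 0.
\]
Next, let $0\neq N\neq M$ be a subrepresentation with $\theta_0(\beta(N))\geq0$. Lemma \ref{lemma: weights} (2) and the stability of the blocks imply that $N'\in\{0,M'\}$, that $N''\in\{0,M''\}$ and that $\beta(N)=\beta(N')\cup\beta(N'')$. So either $N=\langle\beta\rangle$, or $\beta(N)=\gamma$. The subspaces with $\beta(N)=\gamma$ are the graphs of the elements $u\in\fu$, and such a graph is a subrepresentation if and only if $\xi=\partial u$. We conclude that $M$ is $\theta_+$-stable if and only if $\xi\notin\im\partial$. In this case, $\langle\beta\rangle$ is the only proper non-zero subrepresentation of $\theta_0$-slope $0$.

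It follows that two such representations lie in the same $B$-orbit if and only if they are conjugate under the stabilizer of $\langle\beta\rangle$ in $B$. This is the semidirect product of $1+\fu$ with the Borel groups of $\beta$ and $\gamma$, and only scalars in the latter groups fix $M'$ and $M''$. Each of these Borel groups is a direct product of the scalars and the subgroup on which a fixed diagonal entry is $1$. Using this splitting, $\coker\partial$ descends to a vector bundle on $X_\beta\times X_\gamma$, of rank $a_+=\dim V_{\gamma\beta}-\dim\fu$. We have shown that its projectivization maps bijectively onto $X_+-X^\circ$.

Exchanging $\beta$ and $\gamma$ describes $X_--X^\circ$ in the same way, with some rank $a_-$. If $X_\beta\times X_\gamma$ is empty, then $X_+=X_-$. Otherwise
\[
 [X_+]-[X_-] \quad = \quad \bigl([\P^{a_+-1}]-[\P^{a_--1}]\bigr)\,[X_\beta]\,[X_\gamma],
\]
where $\P^{-1}=\emptyset$. The right hand side lies in $\Z[\L]$ by the inductive hypothesis.
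\end{proof}

\begin{cor}\label{cor: constant}
The following varieties have constant classes:
\begin{enumerate}
 \item every fine moduli space $\cM^\Theta_\ud$;
 \item every flag variety $\Fl_{\ue^\bullet}(M)$ of a rigid representation $M$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\cB$ have $d_p$ elements over $p$, and assume that every $\Theta$-semistable representation of dimension $\ud$ is $\Theta$-stable. Choose a generic weight $\theta$ whose values on $\cB_p$ are very close to $\Theta_p$. Then $\Theta$-stable implies $\theta$-stable, which implies $\Theta$-semistable. So the three notions agree.

For (1), let $\cE$ consist of all triples. Then $X(\cE,\theta)$ is the fibre product of the complete flag bundles of the universal bundles on $\cM^\Theta_\ud$. The claim follows from Theorem \ref{thm: moduli} and Lemma \ref{lemma: constant} (1).

For (2), assume first that $M$ is exceptional, of dimension $\ud$. By \cite[Theorem 6.1]{Sch92}, it is stable for some $\Theta$. Its orbit is dense in $\Rep_\ud$ and closed in the semistable locus, so it equals the semistable locus. Let $\beta^i\subset\cB$ consist of the $e^i_p$ smallest elements of each $\cB_p$. Let $\cE$ be the set of triples $(\alpha,b,c)$ such that $b\in\beta^i$ implies $c\in\beta^i$ for every $i$. This is a pattern. Since the automorphisms of $M$ are scalars, $X(\cE,\theta)$ is the variety of tuples of complete flags in the spaces $M_p$ whose members of dimensions $\ue^i$ form a subrepresentation for every $i$. It is a tower of projective bundles over $\Fl_{\ue^\bullet}(M)$, and we conclude as before.

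Finally, let $M=M'\oplus M''$, and let $\Gm$ act by scaling $M''$. The fixed locus in $\Fl_{\ue^\bullet}(M)$ is a disjoint union of products of flag varieties of $M'$ and of $M''$. Lemma \ref{lemma: constant} (2) and induction on the number of summands finish the proof.
\end{proof}

\section{Semisimplicity of quantum cohomology}
\label{section: main}

\begin{thm}\label{thm: main}
Let $X$ be a smooth projective variety whose class in $\KV$ is constant. Then $X$ has generically semisimple big quantum cohomology. This applies whenever $X$ is a disjoint union of finitely many locally closed subvarieties of the form $\A^a\times\Gm^b$.
\end{thm}

\begin{proof}
By Theorem \ref{thm: measure}, we have $\delta(X)=\delta([X])=0$. A variety with a decomposition as in the second claim has its class in $\Z[\L]$.
\end{proof}

\begin{thm}\label{thm: quivers}
Let $M$ be a rigid representation. Then $[\Gr_\ue(M)]=\sum b_{2i}(\Gr_\ue(M))\,\L^i$ for all $\ue$. All quiver Grassmannians $\Gr_\ue(M)$, all flag varieties $\Fl_{\ue^\bullet}(M)$ and all fine moduli spaces $\cM^\Theta_\ud$ have generically semisimple big quantum cohomology.
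\end{thm}

\begin{proof}
By Theorem \ref{thm: rigid}, the class of $\Gr_\ue(M)$ is a polynomial in $\L$. The virtual Poincar\'e polynomial sends $\L$ to $x^2$ and a smooth projective variety to its Poincar\'e polynomial, which identifies the coefficients. The remaining claims follow from Corollary \ref{cor: constant} and Theorem \ref{thm: main}.
\end{proof}

\begin{cor}\label{cor: torus}
Let a torus act on a smooth projective variety $X$. Then $X$ has generically semisimple big quantum cohomology if and only if every component of the fixed locus has. In particular, this is the case if there are only finitely many fixed points, and hence for every rational homogeneous space $G/P$.
\end{cor}

\begin{proof}
A general one-parameter subgroup has the same fixed locus $F$, which is smooth, and its action is linear in a suitable projective embedding. By Lemma \ref{lemma: constant} (2) and Theorem \ref{thm: measure}, $\delta(X)$ is the sum of the defects of the components of $F$. All of these are non-negative.
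\end{proof}

\begin{rem}
Corollary \ref{cor: torus} covers also smooth projective spherical varieties and Hilbert schemes of points on smooth projective toric surfaces. Samokhin and van der Kallen construct in \cite{SvdK24} a full exceptional collection on every $G/P$. So both properties that Dubrovin's conjecture predicts to be equivalent hold for all rational homogeneous spaces. By \cite{Tel12}, the Gromov--Witten theory of all varieties in Theorems \ref{thm: main} and \ref{thm: quivers} is determined by its genus $0$ part.
\end{rem}

\begin{cor}\label{cor: type}
A connected acyclic quiver is of Dynkin or extended Dynkin type if and only if each of its quiver Grassmannians that is a smooth variety has generically semisimple big quantum cohomology.
\end{cor}

\begin{proof}
For a quiver of Dynkin or extended Dynkin type, the quiver Grassmannians of all indecomposable representations have cell decompositions by \cite{CEFR21}. The last step in the proof of Corollary \ref{cor: constant} does not use rigidity. It shows that all quiver Grassmannians of such a quiver have constant classes, so Theorem \ref{thm: main} applies to the smooth ones. For a wild quiver, every projective variety is a quiver Grassmannian by \cite{Rin18}, and an elliptic curve has positive defect.
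\end{proof}

\subsection{Limiting examples}
Corollary \ref{cor: type} shows that rigidity cannot be omitted from Theorem \ref{thm: quivers}. Two further examples delimit Theorem \ref{thm: main}.

\begin{ex}[Small quantum cohomology]
The isotropic Grassmannian $\mathrm{IG}(2,6)$ decomposes into Schubert cells, but its small quantum cohomology is not semisimple (\cite{CP11}, \cite{GMS15}). Thus Theorem \ref{thm: main} fails for the small quantum product.
\end{ex}

\begin{ex}[Property (S)]\label{ex: barlow}
Let $Y$ be a connected smooth projective variety with nef canonical class. Then all non-zero homogeneous elements of $\Lambda_Y$ have degree $\leq0$. The quantum product of classes of degrees $k$ and $l$ therefore has components only in cohomological degrees $\geq k+l$. So the classes of positive degree span a nilpotent ideal, and $\sigma(Y)=1$.

Barlow's surface (\cite{Bar85}) is simply connected and minimal of general type, with $p_g=0$ and $b_2=9$, and its Chow group of zero cycles is $\Z$. It has property (S), but its defect is $10$. This shows that Theorem \ref{thm: quivers} does not follow from the cohomological properties of $\Gr_\ue(M)$ that are established in \cite{CEFR21}.
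\end{ex}

\begin{small}
\begin{thebibliography}{99}

\bibitem{Bar85} R.~Barlow. A simply connected surface of general type with $p_g=0$, and: Rational equivalence of zero cycles for some more surfaces with $p_g=0$. \emph{Invent. Math.} 79 (1985), 293--301 and 303--308.

\bibitem{Bay04} A.~Bayer. Semisimple quantum cohomology and blowups. \emph{Int. Math. Res. Not.} 2004, no.~40, 2069--2083.

\bibitem{Bit04} F.~Bittner. The universal Euler characteristic for varieties of characteristic zero. \emph{Compos. Math.} 140 (2004), 1011--1032.

\bibitem{BH95} H.~Boden and Y.~Hu. Variations of moduli of parabolic bundles. \emph{Math. Ann.} 301 (1995), 539--559.

\bibitem{BLL04} A.~Bondal, M.~Larsen and V.~Lunts. Grothendieck ring of pretriangulated categories. \emph{Int. Math. Res. Not.} 2004, no.~29, 1461--1495.

\bibitem{BMRRT06} A.~Buan, R.~Marsh, M.~Reineke, I.~Reiten and G.~Todorov. Tilting theory and cluster combinatorics. \emph{Adv. Math.} 204 (2006), 572--618.

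\bibitem{CC06} P.~Caldero and F.~Chapoton. Cluster algebras as Hall algebras of quiver representations. \emph{Comment. Math. Helv.} 81 (2006), 595--616.

\bibitem{CK06} P.~Caldero and B.~Keller. From triangulated categories to cluster algebras II. \emph{Ann. Sci. \'Ecole Norm. Sup.} 39 (2006), 983--1009.

\bibitem{CEFR21} G.~Cerulli Irelli, F.~Esposito, H.~Franzen and M.~Reineke. Cell decompositions and algebraicity of cohomology for quiver Grassmannians. \emph{Adv. Math.} 379 (2021), 107544.

\bibitem{CMP10} P.-E.~Chaput, L.~Manivel and N.~Perrin. Quantum cohomology of minuscule homogeneous spaces III. \emph{Canad. J. Math.} 62 (2010), 1246--1263.

\bibitem{CP11} P.-E.~Chaput and N.~Perrin. On the quantum cohomology of adjoint varieties. \emph{Proc. Lond. Math. Soc.} 103 (2011), 294--330.

\bibitem{Dub98} B.~Dubrovin. Geometry and analytic theory of Frobenius manifolds. \emph{Doc. Math.}, Extra Vol. ICM 1998, II, 315--326.

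\bibitem{Fra19} H.~Franzen. Rationality of rigid quiver Grassmannians. arXiv:1903.04327.

\bibitem{GMS15} S.~Galkin, A.~Mellit and M.~Smirnov. Dubrovin's conjecture for $\mathrm{IG}(2,6)$. \emph{Int. Math. Res. Not.} 2015, no.~18, 8847--8859.

\bibitem{Iri07} H.~Iritani. Convergence of quantum cohomology by quantum Lefschetz. \emph{J. Reine Angew. Math.} 610 (2007), 29--69.

\bibitem{Iri23} H.~Iritani. Quantum cohomology of blowups. arXiv:2307.13555.

\bibitem{IK23} H.~Iritani and Y.~Koto. Quantum cohomology of projective bundles. arXiv:2307.03696.

\bibitem{KKPY25} L.~Katzarkov, M.~Kontsevich, T.~Pantev and T.~Y.~Yu. Birational invariants from Hodge structures and quantum multiplication. arXiv:2508.05105.

\bibitem{Kel05} B.~Keller. On triangulated orbit categories. \emph{Doc. Math.} 10 (2005), 551--581.

\bibitem{Kin94} A.~King. Moduli of representations of finite-dimensional algebras. \emph{Quart. J. Math. Oxford} 45 (1994), 515--530.

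\bibitem{Lor15} O.~Lorscheid. Schubert decompositions for quiver Grassmannians of tree modules. With an appendix by T.~Weist. \emph{Algebra Number Theory} 9 (2015), 1337--1362.

\bibitem{LW19} O.~Lorscheid and T.~Weist. Quiver Grassmannians of extended Dynkin type $D$, Part I. \emph{Mem. Amer. Math. Soc.} 261 (2019).

\bibitem{PS21} N.~Perrin and M.~Smirnov. On the big quantum cohomology of coadjoint varieties. arXiv:2112.12436.

\bibitem{Rei03} M.~Reineke. The Harder--Narasimhan system in quantum groups and cohomology of quiver moduli. \emph{Invent. Math.} 152 (2003), 349--368.

\bibitem{Rin18} C.~M.~Ringel. Quiver Grassmannians for wild acyclic quivers. \emph{Proc. Amer. Math. Soc.} 146 (2018), 1873--1877.

\bibitem{RW20} D.~Rupel and T.~Weist. Cell decompositions for rank two quiver Grassmannians. \emph{Math. Z.} 295 (2020), 993--1038.

\bibitem{SvdK24} A.~Samokhin and W.~van der Kallen. Highest weight category structures on $\mathrm{rep}(B)$ and full exceptional collections on generalized flag varieties over $\Z$. arXiv:2407.13653.

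\bibitem{Sch92} A.~Schofield. General representations of quivers. \emph{Proc. London Math. Soc.} 65 (1992), 46--64.

\bibitem{Tel12} C.~Teleman. The structure of 2D semi-simple field theories. \emph{Invent. Math.} 188 (2012), 525--588.

\bibitem{Tha96} M.~Thaddeus. Geometric invariant theory and flips. \emph{J. Amer. Math. Soc.} 9 (1996), 691--723.

\end{thebibliography}
\end{small}

\end{document}
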